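\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\MCP}{\mathsf{MCP}}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1.}}

\title{Optimal transport with branching distance costs:\\ curvature bounds and arbitrary obstacles}
\author{Claude}
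\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Monge problem for a lower semicontinuous distance on a Polish space, with no restriction on the branching of geodesics. We characterize the measures $m$ such that an optimal map exists for every first marginal $\mu\ll m$ and every second marginal at finite cost: some mass, on its way to the target, must be able to pass again through the source. From this criterion we obtain optimal maps in every $\MCP(\kappa,N)$ space when the first marginal is absolutely continuous, and in every $\CD(\kappa,\infty)$ space when both marginals are.

As an application we solve the Monge problem in $\R^d$, for any norm and around any open or closed obstacle, when the first marginal is absolutely continuous and gives no mass to the boundary of the obstacle. Examples show that this last hypothesis cannot be dropped, and neither can the hypothesis on the second marginal in infinite dimension.
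\end{abstract}

\section{Introduction}

Let $X$ be a Polish space and $\sd:X\times X\to[0,+\infty]$ a lower semicontinuous distance. Given two Borel probability measures $\mu,\nu$ on $X$, we look for an \emph{optimal map}: a Borel map $T:X\to X$ with $T_\sharp\mu=\nu$ and
\[
\int \sd(x,T(x))\,\mu(dx)=W(\mu,\nu):=\min_{\pi\in\Pi(\mu,\nu)}\int \sd\,d\pi ,
\]
where $\Pi(\mu,\nu)$ is the set of transference plans. The motivating case is the obstacle problem. There $X\subset\R^d$ is the complement of an obstacle, and the cost $\sd_X(x,y)$ is the infimum of the lengths of the curves in $X$ joining $x$ to $y$. Geodesics of $\sd_X$ merge and branch at the obstacle.

We first recall what is known. For the Euclidean distance and $\mu\ll\mathcal L^d$ the existence of optimal maps was established in \cite{EG,CFM,TW,AP}, and it was extended to Riemannian and Finsler manifolds in \cite{FM,BB}. In metric measure spaces the usual method reduces the problem to single transport rays, and so it requires control of branching. Bianchini and Cavalletti \cite{BC} treated non-branching spaces with the measure contraction property $\MCP(\kappa,N)$. Cavalletti then treated $\mathsf{RCD}^*(\kappa,N)$ spaces \cite{CR} and essentially non-branching $\MCP(\kappa,N)$ spaces \cite{CO}. In infinite dimension there are results for Gaussian reference measures: the Wiener space, with both marginals absolutely continuous \cite{CW}, and certain Gaussian measures on Hilbert space \cite{Nol}.

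Less is known when branching is substantial. Crystalline norms on $\R^d$ were treated in \cite{AKP}, and general norms by Champion and De Pascale \cite{CDP}. Kobayashi \cite{Kob} extended their method to metrics on convex sets for which segments are geodesics and $\mathcal L^d$ is locally doubling. Cavalletti \cite{C} proved an existence theorem in branching geodesic spaces under three assumptions on the transport rays. He deduced the existence of an optimal map for $\mu\ll\mathcal L^d$ around a smooth, convex and compact obstacle in Euclidean space. That paper is our starting point.

\subsection{Overview of the paper}

A $\sigma$-finite Borel measure $m$ has the \emph{Monge property} if an optimal map exists for all probability measures $\mu\ll m$ and $\nu$ with $W(\mu,\nu)<+\infty$. A pair $(\alpha,\beta)$ of nonzero finite measures of equal mass is \emph{separated} if the supports are compact and disjoint and $W(\alpha,\beta)<+\infty$. A separated pair \emph{returns} if there is a measure $\sigma$ of the same mass with
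\begin{equation}\label{E:return}
\sigma\ll\alpha,\qquad \sigma\neq\alpha,\qquad W(\alpha,\sigma)+W(\sigma,\beta)=W(\alpha,\beta).
\end{equation}

\begin{theorem}[Theorem \ref{T:exist} and Lemma \ref{L:nec}]\label{T:A}
The measure $m$ has the Monge property if and only if every separated pair $(\alpha,\beta)$ with $\alpha\ll m$ returns.
\end{theorem}

The proof does not decompose the space into transport rays. It has three steps:
\begin{enumerate}
\item given a splitting of the target into two pieces, use \eqref{E:return} to divide the source between them without increasing the cost;
\item iterate on finer and finer partitions of the target, which gives an optimal map for separated marginals;
\item exhaust the first marginal with maps of this kind.
\end{enumerate}
The idea of exchanging targets when the transport meets the source again comes from \cite{CDP}. Here it is applied to measures, and no differentiation theorem is needed.

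In the language of \cite{C}, it follows that the Monge property holds as soon as the initial points of every compact cyclically monotone set are negligible (Proposition \ref{P:initial}). Nothing has to be assumed on the disintegration or on the shape of the chains of rays. In one respect our setting is narrower: \cite{C} also allows Borel distances and monotone plans that are not optimal.

The criterion can be checked from a curvature bound alone.

\begin{theorem}[Corollary \ref{C:mcp} and Theorem \ref{T:cd}]\label{T:B}
Let $(X,\sd,m)$ be a metric measure space, possibly branching, and let $\mu,\nu$ be probability measures with $W(\mu,\nu)<+\infty$. An optimal map exists in each of the following cases:
\begin{enumerate}
\item[(a)] the space satisfies $\MCP(\kappa,N)$ with $N<\infty$, and $\mu\ll m$;
\item[(b)] the space satisfies $\CD(\kappa,\infty)$, and $\mu,\nu\ll m$.
\end{enumerate}
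In {\rm(b)} the hypothesis $\nu\ll m$ cannot be dropped, even for a compact convex subset of a Hilbert space {\rm(}Section \ref{Ss:cube}{\rm)}.
\end{theorem}

Part (a) removes the essential non-branching assumption from \cite{CO}. It covers all $\CD(\kappa,N)$ spaces, by \cite{Raj}, and it gives a new proof of the existence theorem of \cite{CDP}. Part (b) is, to our knowledge, new even for $\mathsf{RCD}(\kappa,\infty)$ spaces.

In a length space the criterion is also local, and this settles the obstacle problem.

\begin{theorem}[Theorem \ref{T:obstacle} and Proposition \ref{P:example}]\label{T:C}
Endow $\R^d$ with any norm and let $X\subset\R^d$ be any open or closed set. Let $\mu,\nu$ be probability measures on $X$ with finite transport cost for $\sd_X$. If $\mu\ll\mathcal L^d$ and $\mu(\partial X)=0$, there is an optimal map for $\sd_X$.

Without the hypothesis $\mu(\partial X)=0$ the statement is false, even for a compact set $X\subset\R^2$ that is the closure of its interior and has finite $\sd_X$-diameter.
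\end{theorem}

Thus convexity, smoothness and compactness of the obstacle, and the Euclidean structure, can all be removed from the theorem of \cite{C}. In fact we show that a measure concentrated on the interior of $X$ has the Monge property for $\sd_X$ exactly when it has it for the norm. The counterexample also shows that the theorem of \cite{CDP} fails if the norm is multiplied by a smooth positive weight.

\subsection{Structure of the paper}

Section \ref{S:prel} fixes the setting and states the results we quote. Section \ref{S:part} proves the splitting lemma. Section \ref{S:sol} proves Theorem \ref{T:A} and relates it to initial points. In Section \ref{S:reg} we localize the criterion and prove Theorem \ref{T:B}. Section \ref{S:app} contains the proof of Theorem \ref{T:C}.

\section{Preliminaries}\label{S:prel}

\subsection{Metric setting}

Throughout, $X$ is Polish and $\sd$ is a lower semicontinuous distance with values in $[0,+\infty]$. Topological notions refer to the Polish topology, which need not be induced by $\sd$. A point $z$ is \emph{between} $x$ and $y$ if $\sd(x,z)+\sd(z,y)=\sd(x,y)<+\infty$. We call $\sd$ a \emph{length distance} if $\sd(x,y)$ is the infimum of the lengths of the $\sd$-continuous curves from $x$ to $y$; see \cite{BBI}.

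\subsection{General facts about optimal transportation}

We use $W$ for finite Borel measures of equal mass. The minimum defining $W$ is attained. The function $W$ is positively homogeneous, countably subadditive, lower semicontinuous along weakly convergent sequences, and satisfies the triangle inequality. See \cite[Chapters 1, 4 and 6]{Vil} for these facts and for the gluing lemma.

If $W(\mu,\nu)<+\infty$, we call $(\mu',\nu')$ a \emph{part} of $(\mu,\nu)$ if $\mu'\le\mu$ and $\nu'\le\nu$ have equal mass and
\[
W(\mu',\nu')+W(\mu-\mu',\nu-\nu')\le W(\mu,\nu).
\]
Equality then holds by subadditivity. If $\pi$ is optimal and $\pi'\le\pi$, the marginals of $\pi'$ form a part. We will need three further results.

\begin{theorem}[Strassen]\label{T:str}
Let $K,Z$ be compact metric spaces with finite measures $\alpha,\theta$, and let $R\subset K\times Z$ be closed. Suppose that $\alpha(A)\le\theta(P_2(R\cap(A\times Z)))$ for every compact $A\subset K$. Then some measure on $R$ has first marginal $\alpha$ and second marginal at most $\theta$.
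\end{theorem}

For equal masses this is \cite[Theorem 11]{Str}. In general one adds to $K$ an isolated point, related to all of $Z$, which carries the missing mass.

\begin{theorem}[{\cite[Theorem 1(a) and Proposition 2.1]{BGMS}}]\label{T:bgms}
An optimal plan of finite cost is concentrated on a Borel cyclically monotone set. If $\pi$ is a probability measure on a Polish space $Y$ and $B\subset Y^n$ is Borel, then either $B\cap (Y')^n=\emptyset$ for some Borel $Y'$ with $\pi(Y')=1$, or $\xi(B)>0$ for some $\xi$ whose marginals all equal $\pi$.
\end{theorem}

\begin{theorem}[Pratelli \cite{Pra}]\label{T:pra}
For a continuous nonnegative cost on Polish spaces and a first marginal without atoms, the infimum over transport maps equals the minimum over plans.
\end{theorem}

\subsection{Curvature conditions}\label{Ss:curv}

A \emph{metric measure space} is a complete separable length space with a locally finite Borel measure $m$ of full support.

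We use $\MCP(\kappa,N)$ in the sense of Ohta \cite{Oht}, and only through two consequences. First, closed bounded sets are compact. Second, put
\[
A_{t,y}:=\{z:\ z\text{ is between $x$ and $y$ and }\sd(x,z)=t\,\sd(x,y)\text{ for some }x\in A\}.
\]
For every sufficiently small ball $O$ there is $t_0>0$ such that
\begin{equation}\label{E:mcp}
m(A_{t,y})\ge \tfrac12\, m(A)\qquad\text{for all compact }A\subset O,\ y\in O,\ 0<t\le t_0 .
\end{equation}

Let $H(\rho):=\int f\log f\,dm$ if $\rho=fm$, and $H(\rho):=+\infty$ if $\rho\not\ll m$. Let $W_2^2$ be the minimal cost for $\sd^2$. In a $\CD(\kappa,\infty)$ space \cite{Stu,LV}, any two probability measures $\omega_0,\omega_1$ with bounded support and finite entropy are joined by a $W_2$-geodesic such that
\begin{equation}\label{E:cd}
H(\omega_t)\le(1-t)H(\omega_0)+tH(\omega_1)-\frac\kappa2\,t(1-t)W_2^2(\omega_0,\omega_1).
\end{equation}
By scaling, the same holds for measures of any common mass. In such a space $m$ is finite on bounded sets \cite[Theorem 4.24]{Stu}.

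\section{Partition of the first marginal}\label{S:part}

We denote points of $X^3$ by $(x,z,y)$.

\begin{definition}
An \emph{intermediate plan} for a separated pair $(\alpha,\beta)$ is a measure $\lambda$ on $X^3$ with $x$-marginal $\alpha$ and $y$-marginal $\beta$ such that
\[
\int\big(\sd(x,z)+\sd(z,y)\big)\,d\lambda\le W(\alpha,\beta).
\]
\end{definition}

Equality is then automatic, and $z$ is between $x$ and $y$ almost everywhere.

\begin{lemma}\label{L:basic}
Let $(\alpha,\beta)$ be separated.
\begin{enumerate}
\item If a nonzero part of $(\alpha,\beta)$ returns, so does $(\alpha,\beta)$.
\item The pair returns if and only if it has an intermediate plan $\lambda$ with $\lambda(\{z\ne x\})>0$ whose $z$-marginal is absolutely continuous with respect to $\alpha$.
\item If $\alpha\ll m$, there is a nonzero part $(\alpha',\beta')$ with $\alpha'=c\,m|_K$, where $c>0$ and $K\subset\spt\alpha$ is compact. If also $\beta\ll m$, we can require that $\beta'$ have bounded density.
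\end{enumerate}
\end{lemma}

\begin{proof}
For the first point, if $\sigma'$ satisfies \eqref{E:return} for the part $(\alpha',\beta')$, take $\sigma=\sigma'+\alpha-\alpha'$.

For the second, given $\sigma$, glue optimal plans for $(\alpha,\sigma)$ and $(\sigma,\beta)$. Conversely, the $z$-marginal $\sigma$ of $\lambda$ satisfies the equality in \eqref{E:return}. Also $W(\sigma,\beta)<W(\alpha,\beta)$, so $\sigma\ne\alpha$.

For the third, take an optimal plan. If $\beta\ll m$, restrict it to a set of positive measure on which the density of $\beta$ at $y$ is bounded. Let $f$ be the density of the resulting first marginal. Choose a compact $K\subset\spt\alpha$ with $m(K)>0$ on which $f\ge c>0$, and multiply the plan by $c1_K(x)/f(x)$.
\end{proof}

\begin{assumption}\label{A:1}
The finite measures $\mu,\nu$ have equal mass, $W(\mu,\nu)<+\infty$, and every separated pair $(\alpha,\beta)$ with $\alpha\le\mu$ and $\beta\le\nu$ returns.
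\end{assumption}

Assumption \ref{A:1} passes to every part of $(\mu,\nu)$.

\begin{lemma}[Splitting]\label{L:split}
Suppose that Assumption \ref{A:1} holds. Let $(\mu_1,\nu_1)$ be a part of $(\mu,\nu)$ and $U$ a Borel set with $\mu_1(X\setminus U)=\nu_1(U)=0$. Then $(\mu|_A,\nu_1)$ is a part of $(\mu,\nu)$ for some Borel set $A\subset U$.
\end{lemma}

\begin{proof}
{\it Step 1.} Put $\nu_0=\nu-\nu_1$ and
\[
F:=\{f\in L^\infty(\mu):\ 0\le f\le 1_U,\ (f\mu,\nu_1)\text{ is a part of }(\mu,\nu)\}.
\]
This set is nonempty. Weak$^*$ convergence of $f$ implies weak convergence of $f\mu$ and $(1-f)\mu$. By lower semicontinuity of $W$, the set $F$ is therefore sequentially weak$^*$ compact, and some $f\in F$ minimizes $W(f\mu,\nu_1)$. It suffices to show that $E:=\{0<f<1\}\subset U$ is $\mu$-negligible.

\step2 Suppose that $\mu(E)>0$. An optimal plan for $(f\mu,\nu_1)$ gives positive mass to some compact subset of $E\times(X\setminus U)$. The marginals $(\alpha,\beta)$ of its restriction to this subset form a separated pair and a part of $(f\mu,\nu_1)$. By Assumption \ref{A:1} there is an intermediate plan $\lambda$ as in Lemma \ref{L:basic}(2).

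Since $\alpha\ll(1-f)\mu$, the $z$-marginal of $\lambda$ has the form $g(1-f)\mu$. Set $\lambda'=(1+g(z))^{-1}\lambda$, and let $\alpha'$ and $\sigma'$ be its $x$- and $z$-marginals. Both are concentrated on $U$, and
\[
\alpha'\le\alpha\le f\mu,\qquad \sigma'\le(1-f)\mu,\qquad \delta:=\int\sd(x,z)\,d\lambda'>0 .
\]
Hence $f'\mu:=f\mu-\alpha'+\sigma'$ defines a function with $0\le f'\le1_U$.

\step3 The plan $(x,y)_\sharp(\lambda-\lambda')+(z,y)_\sharp\lambda'$ transports $\alpha-\alpha'+\sigma'$ to $\beta$ at cost at most $W(\alpha,\beta)-\delta$. Since $(\alpha,\beta)$ is a part of $(f\mu,\nu_1)$,
\[
W(f'\mu,\nu_1)\le W(f\mu,\nu_1)-\delta .
\]
On the other hand $(1-f')\mu=[(1-f)\mu-\sigma']+\alpha'$ and $W(\alpha',\sigma')\le\delta$. The triangle inequality gives
\[
W((1-f')\mu,\nu_0)\le \delta+W((1-f)\mu,\nu_0).
\]
Adding the two inequalities shows that $f'\in F$. The first one then contradicts the choice of $f$.
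\end{proof}

\section{Solution to the Monge problem}\label{S:sol}

\begin{proposition}\label{P:sep}
Suppose that Assumption \ref{A:1} holds and that $\nu$ is concentrated on a compact set $L$ with $\mu(L)=0$. Then there is an optimal map.
\end{proposition}

\begin{proof}
Fix a metric $\varrho$ inducing the topology of $X$. Choose finite Borel partitions $\mathcal P_n$ of $L$ into nonempty sets, each refining the previous one, with $\mathcal P_0=\{L\}$ and with mesh $r_n\to0$. We construct Borel partitions $\{A_P\}_{P\in\mathcal P_n}$ of $X$ such that $A_{P'}\subset A_P$ whenever $P'$ is a cell of the next partition contained in $P$, and
\begin{equation}\label{E:sum}
\mu(A_P)=\nu(P),\qquad \sum_{P\in\mathcal P_n}W(\mu|_{A_P},\nu|_P)=W(\mu,\nu).
\end{equation}
Start with $A_L=X$. To divide $P$ into $P'$ and $P\setminus P'$, restrict an optimal plan for $(\mu|_{A_P},\nu|_P)$ to $X\times P'$. Apply Lemma \ref{L:split} to the resulting part, with $U=A_P\setminus L$. Finitely many such divisions lead from $\mathcal P_n$ to $\mathcal P_{n+1}$.

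Choose $y_P\in P$ and let $T_n=y_P$ on $A_P$. The maps $T_n$ converge uniformly to a Borel map $T$ with $T(A_P)\subset\overline P$. Let $\pi_n$ be a sum of optimal plans for the terms in \eqref{E:sum}. Then $\pi_n$ is optimal for $(\mu,\nu)$ and is concentrated on $\{\varrho(y,T(x))\le r_n\}$. Testing with bounded Lipschitz functions shows that $\pi_n\to(\mathrm{id},T)_\sharp\mu$ weakly. The limit has second marginal $\nu$, and it is optimal by lower semicontinuity.
\end{proof}

\begin{theorem}\label{T:exist}
Under Assumption \ref{A:1} there is an optimal map from $\mu$ to $\nu$.
\end{theorem}

\begin{proof}
{\it Step 1.} Call a Borel map $T:A\to X$, defined on a Borel set, \emph{admissible} if $\nu_T:=T_\sharp(\mu|_A)\le\nu$ and
\[
\int_A\sd(x,T(x))\,\mu(dx)+W(\mu-\mu|_A,\nu-\nu_T)\le W(\mu,\nu).
\]
The empty map is admissible. The union of an increasing sequence of admissible maps is admissible, by monotone convergence and lower semicontinuity of $W$.

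Starting from the empty map $T_1$, choose an admissible extension $T_{n+1}$ of $T_n$ whose domain has measure within $1/n$ of the supremum over all such extensions. The union $T:A\to X$ has no admissible extension to a set of larger measure.

\step2 Let $\pi$ be optimal for the remaining part $(\mu',\nu')=(\mu-\mu|_A,\nu-\nu_T)$. Suppose that $\pi$ is not concentrated on the diagonal. Then $\pi(U\times V)>0$ for some disjoint compact sets $U,V$. Let $\nu_1$ be the second marginal of $\pi|_{U\times V}$. Lemma \ref{L:split} gives $A'\subset U\setminus A$ such that $(\mu|_{A'},\nu_1)$ is a part of $(\mu',\nu')$. In particular $\mu(A')>0$. By Proposition \ref{P:sep} this part has an optimal map, which extends $T$ admissibly to $A\cup A'$. This is a contradiction.

Hence $\mu'=\nu'$, and we extend $T$ by the identity.
\end{proof}

\begin{remark}
Under Assumption \ref{A:1} every optimal plan $\pi$ is a weak limit of plans induced by optimal maps. Partition $X$ into countably many Borel sets $A_i$ of small $\varrho$-diameter, apply the theorem to the marginals of each $\pi|_{A_i\times X}$, and join the maps.
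\end{remark}

The next lemma gives the converse and completes the proof of Theorem \ref{T:A}.

\begin{lemma}\label{L:nec}
Let $(\alpha,\beta)$ be separated. If there is an optimal map from $2\alpha$ to $\alpha+\beta$, then $(\alpha,\beta)$ returns.
\end{lemma}

\begin{proof}
Let $T$ be such a map, $A=T^{-1}(\spt\beta)$ and $\tau=2\alpha|_A$. Then $T_\sharp\tau=\beta$ and $T_\sharp(2\alpha-\tau)=\alpha$, so
\[
W(\tau,\beta)+W(2\alpha-\tau,\alpha)\le W(2\alpha,\alpha+\beta)\le W(\alpha,\beta).
\]
Put $\sigma=(\alpha+\tau)/2$. Its density with respect to $\alpha$ takes only the values $1/2$ and $3/2$, so $\sigma\ne\alpha$. By subadditivity,
\[
2W(\alpha,\sigma)\le W(2\alpha-\tau,\alpha),\qquad 2W(\sigma,\beta)\le W(\alpha,\beta)+W(\tau,\beta).
\]
Adding these gives \eqref{E:return}.
\end{proof}

\begin{corollary}\label{C:no}
Let $\mu$ be a probability measure without atoms on a compact set $K$, and let $o\notin K$. Suppose that $\sd$ is finite and continuous on $(K\cup\{o\})^2$, and that no $z\in K$ is between $o$ and a point $x\in K\setminus\{z\}$. Then the Monge problem from $\mu$ to $(\mu+\delta_o)/2$ has no minimizer.
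\end{corollary}

\begin{proof}
By Lemma \ref{L:basic}(2) the pair $(\mu,\delta_o)$ does not return, so by Lemma \ref{L:nec} no map attains the value $W$. By Theorem \ref{T:pra} this value is the infimum over maps.
\end{proof}

\subsection{Initial points}

Let $\Gamma\subset\{0<\sd<+\infty\}$ be cyclically monotone. A point $z\in P_1(\Gamma)$ is \emph{initial} if there are no $I\ge0$ and $(x_i,y_i)\in\Gamma$, $0\le i\le I$, with
\begin{equation}\label{E:cycle}
z\ne x_0,\qquad \sd(x_0,z)+\sd(z,y_I)+\sum_{i<I}\sd(x_{i+1},y_i)=\sum_{i\le I}\sd(x_i,y_i).
\end{equation}
This is the notion used in \cite[Section 3]{C}. Indeed \eqref{E:cycle} says that $(x_0,y_I)$ closes a cycle of zero cost and that $z\neq x_0$ is between $x_0$ and $y_I$. In \cite{C}, negligibility of initial points is deduced from the non-degeneracy assumption, and the other assumptions are used to construct the map.

\begin{proposition}\label{P:initial}
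Suppose that the initial points of every compact cyclically monotone set $\Gamma\subset\{0<\sd<+\infty\}$ form an $m$-negligible set. Then $m$ has the Monge property.
\end{proposition}

\begin{proof}
Let $(\alpha,\beta)$ be a separated pair of probability measures with $\alpha\ll m$, and let $\pi$ be an optimal plan. Let $B_I\subset(X^2)^{I+2}$ be the Borel set of the tuples $((x_i,y_i)_{i\le I},(z,w))$ satisfying \eqref{E:cycle}.

Suppose that the first alternative of Theorem \ref{T:bgms} holds for every $B_I$. By inner regularity there is a compact cyclically monotone $\Gamma\subset\{0<\sd<+\infty\}$ with $\pi(\Gamma)>0$ and $B_I\cap\Gamma^{I+2}=\emptyset$ for all $I$. Every point of $P_1(\Gamma)$ is then initial, contrary to the hypothesis.

So some $B_I$ carries a nonzero measure $\xi$ whose marginals are all at most $\pi/(I+1)$. Put $\pi'=\sum_{i\le I}(x_i,y_i)_\sharp\xi\le\pi$ and
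\[
\lambda=(x,x,y)_\sharp(\pi-\pi')+\sum_{i<I}(x_{i+1},x_{i+1},y_i)_\sharp\xi+(x_0,z,y_I)_\sharp\xi .
\]
By \eqref{E:cycle} this is an intermediate plan as in Lemma \ref{L:basic}(2). Theorem \ref{T:A} applies.
\end{proof}

\section{Regularity of the interpolation}\label{S:reg}

\subsection{Localization}

A ball $B=\{\sd(o,\cdot)\le r\}$, with $r>0$, is \emph{regular} if it is a compact neighbourhood of $o$ and $\sd$ is continuous on $B\times B$. Smaller concentric balls are then regular too.

\begin{proposition}\label{P:local}
Let $\sd$ be a length distance. Suppose that $m$-almost every point is the centre of a regular ball $B$ such that every separated pair $(\alpha,\beta)$ supported in $B$, with $\alpha\ll m$, returns. Then $m$ has the Monge property.
\end{proposition}

\begin{proof}
Let $(\alpha,\beta)$ be any separated pair with $\alpha\ll m$. Choose a ball $B$ as in the statement, with centre $o\in\spt\alpha$. Since $\sd(o,\cdot)$ has a positive infimum on $\spt\beta$, we can decrease the radius $r$ so that $B\cap\spt\beta=\emptyset$. By Lemma \ref{L:basic}(1) we can assume that $\alpha$ is supported in the concentric ball of radius $r/2$.

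Let $S=\{\sd(o,\cdot)=r\}$, and let $x\in\spt\alpha$ and $y\in\spt\beta$ be at finite distance. Every curve from $x$ to $y$ meets $S$, so
\[
\sd(x,y)=\inf_{w\in S}\big(\sd(x,w)+\sd(w,y)\big).
\]
The function being minimized is Lipschitz with respect to $\sd$, hence continuous on the compact set $S$. The infimum is therefore attained. By von Neumann's theorem \cite[Theorem 5.5.2]{Sri} there is a universally measurable choice of a minimizer $w(x,y)$.

Let $\beta'=w_\sharp\pi$, where $\pi$ is optimal for $(\alpha,\beta)$. Then $W(\alpha,\beta')+W(\beta',\beta)\le W(\alpha,\beta)$. The pair $(\alpha,\beta')$ is separated and supported in $B$, so some $\sigma$ satisfies \eqref{E:return} for it. By the triangle inequality the same $\sigma$ works for $(\alpha,\beta)$. Theorem \ref{T:A} applies.
\end{proof}

For the rest of this section $\sd$ is finite and induces the topology, and $m$ is locally finite. The next lemma adapts the argument used for initial points in \cite{BC,C}.

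\begin{lemma}\label{L:evol}
Let $(\alpha,\beta)$ be separated, with $\alpha=c\,m|_K$ and $K$ compact. Suppose that there is $C_0$ with the following property. For every $\ve>0$ some intermediate plan is concentrated on $\{0<\sd(x,z)\le\ve\}$ and has $z$-marginal $fm$ with $\int f\log^+f\,dm\le C_0$. Then $(\alpha,\beta)$ returns.
\end{lemma}

\begin{proof}
Let $K^\ve$ be the closed $\ve$-neighbourhood of $K$. For $R>1$,
\[
\int_{X\setminus K}f\,dm\le R\,m(K^\ve\setminus K)+\frac{C_0}{\log R}.
\]
Since $m(K^\ve\setminus K)\to0$, we can choose $R$ and then $\ve$ so that the right side is less than $\alpha(X)$. The corresponding plan gives positive mass to $\{z\in K\}$. Replacing $z$ by $x$ whenever $z\notin K$, we obtain a plan as in Lemma \ref{L:basic}(2).
\end{proof}

\subsection{Evolution towards a point}

For a compact set $A$ and a point $y$ let
\[
A_y^{\delta,\ve}:=\{z:\ z\text{ is between $x$ and $y$ and }\delta\le\sd(x,z)\le\ve\text{ for some }x\in A\}.
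\]

\begin{assumption}[Non-degeneracy towards points]\label{A:2}
Almost every point, with respect to $m$, has a neighbourhood $O$ with the following property. For any disjoint compact sets $K,L\subset O$ there is $c>0$ such that, for every $\ve>0$, one can find $\delta>0$ with
\[
m(A_y^{\delta,\ve})\ge c\,m(A)\qquad\text{for all compact }A\subset K\text{ and all }y\in L.
\]
\end{assumption}

This is a weaker form of the condition introduced by Cavalletti and Huesmann \cite{CH} for strictly convex costs. The use of finitely many targets in Step 2 below also follows \cite{CDP,CH}. In \cite{CH} non-branching keeps the evolutions towards different targets disjoint. We obtain disjointness by choosing generic weights, and we recover the prescribed target by a minimax argument.

\begin{theorem}\label{T:point}
Let $(X,\sd)$ be a separable, locally compact length space. If $m$ satisfies Assumption \ref{A:2}, then it has the Monge property.
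\end{theorem}

\begin{proof}
Such a space is Polish, being open in its completion. Take a point $o$ and a neighbourhood $O$ as in Assumption \ref{A:2}. Choose a closed ball $B\subset O$ centred at $o$ such that the concentric closed ball $Z$ of twice the radius is compact. Points between two points of $B$ lie in $Z$.

By Proposition \ref{P:local} and Lemma \ref{L:basic}, after scaling, it suffices to consider a separated pair supported in $B$ with $\alpha=m|_K$. Put $L=\spt\beta$, take $c$ from Assumption \ref{A:2}, fix $\ve>0$ and take the corresponding $\delta$. The set
\[
\Sigma:=\{(x,z,y)\in K\times Z\times L:\ z\text{ is between $x$ and $y$},\ \delta\le\sd(x,z)\le\ve\}
\]
is compact. Let $\mathcal C$ be the set of measures on $\Sigma$ with $x$-marginal $\alpha$ and $z$-marginal at most $m/c$. It is convex and weakly compact. By Lemma \ref{L:evol} it is enough to show that $\mathcal C$ contains an intermediate plan.

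\step1 Fix $y\in L$ and apply Theorem \ref{T:str} with $\theta=m|_Z/c$ and $R=\{(x,z):(x,z,y)\in \Sigma\}$. Its hypothesis is Assumption \ref{A:2}. We obtain $\lambda_y\in\mathcal C$ whose third coordinate is constantly $y$.

\step2 For $\psi\in C(L)$ put $\varphi(x)=\min_{y\in L}(\sd(x,y)-\psi(y))$. We claim that
\begin{equation}\label{E:dual}
\min_{\lambda\in\mathcal C}\int\big(\sd(x,y)-\psi(y)\big)\,d\lambda\le\int\varphi\,d\alpha .
\end{equation}
Given $\eta>0$, choose $y_1,\dots,y_n\in L$ with $\min_i(\sd(x,y_i)-\psi(y_i))\le\varphi(x)+\eta$ on $K$. A function has at most countably many level sets of positive $\alpha$-measure. We can therefore choose numbers $b_i$ with $|b_i-\psi(y_i)|<\eta$ such that
\[
\alpha\big(\{\sd(\cdot,y_i)-b_i=\sd(\cdot,y_k)-b_k\}\big)=0\qquad\text{for }i\ne k.
\]
The disjoint open sets
\[
V_i:=\{\sd(\cdot,y_i)-b_i<\sd(\cdot,y_k)-b_k\ \text{ for all }k\ne i\}
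\]
then cover $\alpha$-almost all of $K$. If $x\in V_i$ and $z$ is between $x$ and $y_i$, then for $k\ne i$
\[
\sd(z,y_i)-b_i=\sd(x,y_i)-b_i-\sd(x,z)<\sd(x,y_k)-b_k-\sd(x,z)\le\sd(z,y_k)-b_k ,
\]
so $z\in V_i$. Hence the $z$-marginal of $\lambda_{y_i}|_{\{x\in V_i\}}$ is at most $m|_{V_i}/c$, and
\[
\lambda:=\sum_i\lambda_{y_i}|_{\{x\in V_i\}}\in\mathcal C .
\]
For this $\lambda$ the integrand in \eqref{E:dual} is at most $\varphi(x)+3\eta$. The claim follows.

\step3 The function
\[
\Phi(\lambda,\psi):=\int\big(\sd(x,y)-\psi(y)\big)\,d\lambda+\int\psi\,d\beta
\]
on $\mathcal C\times C(L)$ is affine and continuous in each variable, and $\mathcal C$ is compact and convex. The minimax theorem \cite{Sio}, \eqref{E:dual} and the inequality $\varphi(x)+\psi(y)\le\sd(x,y)$ give
\[
\min_{\lambda}\sup_\psi\Phi=\sup_\psi\min_\lambda\Phi\le\sup_\psi\Big(\int\varphi\,d\alpha+\int\psi\,d\beta\Big)\le W(\alpha,\beta).
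\]
The supremum over $\psi$ is infinite unless the $y$-marginal of $\lambda$ is $\beta$. A minimizer therefore has this marginal and satisfies $\int\sd(x,y)\,d\lambda\le W(\alpha,\beta)$. Being concentrated on $\Sigma$, it is an intermediate plan.
\end{proof}

\begin{corollary}\label{C:mcp}
The following measures have the Monge property:
\begin{enumerate}
\item the reference measure of any $\MCP(\kappa,N)$ space with $N<\infty$;
\item $\mathcal L^d$ on an open convex set, for any distance that induces the Euclidean topology and for which segments are geodesics; in particular, $\mathcal L^d$ on $\R^d$ for any norm.
\end{enumerate}
\end{corollary}

\begin{proof}
We check Assumption \ref{A:2}. In the first case use \eqref{E:mcp}, with $t\diam(K\cup L)\le\ve$ and $\delta=t\,\sd(K,L)$. In the second case use the points $z=(1-t)x+ty$. For small $t\in(0,1/2]$ we have $\sd(x,z)\le\ve$ on $K\times L$, and by compactness $\sd(x,z)$ has a positive minimum there. The map $x\mapsto z$ multiplies volume by $(1-t)^d\ge2^{-d}$.
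\end{proof}

On open convex sets, the second point removes the doubling and compact support hypotheses of \cite{Kob}.

\subsection{Evolution towards an absolutely continuous measure}

\begin{theorem}\label{T:cd}
Let $(X,\sd,m)$ be a $\CD(\kappa,\infty)$ space. If $\mu,\nu\ll m$ are probability measures with $W(\mu,\nu)<+\infty$, there is an optimal map.
\end{theorem}

The curvature condition concerns the cost $\sd^2$. As in \cite{BB}, we relate the two costs by writing the distance as an action with free travel time:
\[
\sd=\inf_{\tau>0}\Big(\frac{\sd^2}{2\tau}+\frac\tau2\Big).
\]
Different particles then travel for different times. We randomize their departure times, so that only a small density enters or leaves at each instant. We then improve the paths by inserting the geodesics of \eqref{E:cd}; this last device is inspired by Rajala's construction of interpolations with bounded density \cite{Raj}.

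\begin{proof}
By Theorem \ref{T:exist} and Lemma \ref{L:basic}, it suffices to prove that a separated pair of probability measures returns when $\alpha=c\,m|_K$ and $\alpha,\beta\le Mm$. Let $\pi$ be an optimal plan for it, and put
\[
L=\spt\beta,\qquad \delta=\sd(K,L),\qquad D=\diam(K\cup L),\qquad Z=\{\sd(\cdot,K)\le D\},
\]
\[
\Lambda=\lceil D/\delta\rceil+1,\qquad C=m(Z)+5|\kappa|D^2 .
\]
Fix integers $q\ge4$ and $n\ge1$, and set
\[
\eta=\frac{\delta}{qn},\qquad a=2n,\qquad b=qn,\qquad J=\Lambda qn .
\]

\step1 {\it Departure and arrival times.} Let $(x,y)$ have law $\pi$, and let $s$ be independent of $(x,y)$ and uniform on $\{1,\dots,n\}$. Put $j=\lceil\sd(x,y)/\eta\rceil$ and $s'=s+j$. Then
\[
1\le s\le n<a<b\le s'\le J .
\]
Denote by $\hat\alpha$ and $\hat\beta$ the laws of $(s,x)$ and $(s',y)$. Their time slices $\alpha_k(A)=\hat\alpha(\{k\}\times A)$ and $\beta_k(A)=\hat\beta(\{k\}\times A)$ satisfy
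\begin{equation}\label{E:slices}
\alpha_k,\ \beta_k\le\frac Mn\,m\qquad\text{for every }k,
\end{equation}
because, given $(x,y)$, each value of $s$ or of $s'$ has probability at most $1/n$.

Let $\mathcal E_0$ be the minimum of $\int\sd(x,y)^2/(s'-s)$ over $\Pi(\hat\alpha,\hat\beta)$. The mean of $s'-s$ is the same for all these plans. Using the plan just constructed as a competitor, and $\sd\le\eta j\le\sd+\eta$, we get
\begin{equation}\label{E:cost}
\frac{\mathcal E_0}{2\eta}+\frac\eta2\,\E(s'-s)\le\int\Big(\frac{\sd^2}{2\eta j}+\frac{\eta j}2\Big)\,d\pi\le W(\alpha,\beta)+\frac\eta2 .
\end{equation}

\step2 {\it Schedules.} A \emph{schedule} is the law of a random finite sequence $(\gamma_k)_{s\le k\le s'}$ in $X$, with random $s,s'$, such that $(s,\gamma_s)$ has law $\hat\alpha$ and $(s',\gamma_{s'})$ has law $\hat\beta$. Its energy satisfies
\[
\E\sum_{k=s}^{s'-1}\sd(\gamma_k,\gamma_{k+1})^2\ge\E\,\frac{\sd(\gamma_s,\gamma_{s'})^2}{s'-s}\ge\mathcal E_0 .
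\]
Call the schedule \emph{optimal} if its energy is $\mathcal E_0$. In that case the triangle and Cauchy--Schwarz inequalities used above are equalities, so almost surely
\begin{equation}\label{E:speed}
\sd(\gamma_k,\gamma_l)=\frac{l-k}{s'-s}\,\sd(\gamma_s,\gamma_{s'})\qquad(s\le k\le l\le s').
\end{equation}
In particular every $\gamma_k$ lies in $Z$. Let $\rho_k$ be the law of $\gamma_k$ on the event $\{s\le k\le s'\}$, without normalization.

There is an optimal schedule for which all the $\rho_k$ have finite entropy. To see this, divide a minimizer for $\mathcal E_0$ according to the finitely many values of $(s,s')$. Join the two marginals of each piece by a geodesic satisfying \eqref{E:cd}, and glue $W_2$-optimal plans between its values at consecutive multiples of $1/(s'-s)$. The energy is at most $\mathcal E_0$. Each $\rho_k$ is a finite sum of measures of finite entropy on $Z$, and so has finite entropy.

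\step3 {\it Rerouting.} Take an optimal schedule and times $k<l$. Let $\omega_0,\omega_1$ be the laws of $\gamma_k,\gamma_l$ on the event $\Omega=\{s\le k,\ l\le s'\}$. Suppose that they have finite entropy, and join them by a geodesic $\omega_t$ satisfying \eqref{E:cd}. Leave the schedule unchanged outside $\Omega$. On $\Omega$, glue together
\begin{itemize}
\item the law of the past $(s,\gamma_s,\dots,\gamma_k)$;
\item $W_2$-optimal plans between the measures $\omega_t$ at consecutive multiples of $1/(l-k)$;
\item the law of the future $(\gamma_l,\dots,\gamma_{s'},s')$.
\end{itemize}
The result is a schedule. The energy spent on $\Omega$ between $k$ and $l$ becomes $W_2^2(\omega_0,\omega_1)/(l-k)$, which is at most its previous value. The rest of the energy is unchanged, so the new schedule is optimal. The measures $\rho_i$ with $i\le k$ or $i\ge l$ do not change. If $\Omega$ is negligible we do nothing. We call this operation \emph{rerouting on $[k,l]$}.

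We will use the following bounds, for measures on $Z$:
\begin{align}
&H(\rho)\ge-m(Z),\qquad H(\omega)\le H(\rho)+m(Z)\quad\text{if }\omega\le\rho; \label{E:ent1}\\
&H(\omega+\theta)\le H(\omega)+M/n\quad\text{if }\theta\le(M/n)\,m\text{ and }(\omega+\theta)(X)\le1. \label{E:ent2}
\end{align}
The first line follows from $f\log f\ge-1$ and from $g\log g\le f\log^+f\le f\log f+1$ for $0\le g\le f$. The second follows from convexity:
\[
(f+g)\log(f+g)-f\log f\le g\,(1+\log(f+g))\le g\,(f+g).
\]
Since $\diam Z\le3D$, the curvature term in \eqref{E:cd} is at most $5|\kappa|D^2\,t(1-t)$.

\step4 {\it The entropy estimate.} Let $h_a$ and $h_b$ be the infima of $H(\rho_a)$ and $H(\rho_b)$ over optimal schedules. They are finite by Step 2 and \eqref{E:ent1}.

Start from an optimal schedule with $R:=H(\rho_b)+C<+\infty$, and note that $R\ge0$. Reroute successively on $[k,b]$ for $k=1,\dots,a-1$. This never changes $\rho_b$. At stage $k$ we have $\Omega=\{s\le k\}$, $\omega_0=\rho_k$ and $\omega_1\le\rho_b$, and the new $\rho_{k+1}$ equals $\omega_{1/(b-k)}+\alpha_{k+1}$. By \eqref{E:cd}, \eqref{E:slices}, \eqref{E:ent1} and \eqref{E:ent2},
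\[
H(\rho_{k+1})\le\Big(1-\frac1{b-k}\Big)H(\rho_k)+\frac R{b-k}+\frac Mn .
\]
Since $\rho_1=\alpha_1$ has entropy at most $M/n$, induction gives $H(\rho_k)\le kR/b+kM/n$. In particular all the entropies needed for rerouting are finite. Taking $k=a$ and then the infimum over the starting schedule,
\begin{equation}\label{E:forward}
h_a\le\frac2q\,(h_b+C)+2M .
\end{equation}

Now start from an optimal schedule with $R':=H(\rho_a)+C<+\infty$; again $R'\ge0$. Reroute successively on $[a,l]$ for $l=J,J-1,\dots,b+1$. This never changes $\rho_a$. At stage $l$ we have $\Omega=\{s'\ge l\}$, $\omega_0\le\rho_a$ and $\omega_1=\rho_l$, and the new $\rho_{l-1}$ equals $\omega_{1-1/(l-a)}+\beta_{l-1}$. Hence
\[
H(\rho_{l-1})\le\Big(1-\frac1{l-a}\Big)H(\rho_l)+\frac{R'}{l-a}+\frac Mn .
\]
Starting from $\rho_J=\beta_J$ we get $H(\rho_l)\le R'+(J-l+1)M/n$, and therefore
\begin{equation}\label{E:backward}
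h_b\le h_a+C+\Lambda qM .
\end{equation}

Insert \eqref{E:backward} in \eqref{E:forward}, and use $q\ge4$ and $h_a+2C\ge0$. This gives $h_a\le\frac12h_a+C+2(\Lambda+1)M$, that is,
\[
h_a\le2C+4(\Lambda+1)M .
\]
So some optimal schedule has $\rho_a=f_nm$ with $\int f_n\log^+f_n\,dm\le C_0$, where $C_0$ depends on neither $n$ nor $q$.

\step5 {\it Conclusion.} Let $\lambda_n$ be the law of $(x,z,y)=(\gamma_s,\gamma_a,\gamma_{s'})$ for this schedule. Its marginals are $\alpha$, $f_nm$ and $\beta$. We have $n/J\le(a-s)/(s'-s)\le a/b$. By \eqref{E:speed}, $\lambda_n$ is thus concentrated on the closed set
\[
\Big\{\frac{\delta}{\Lambda q}\le\sd(x,z)\le\frac{2D}q\Big\}.
\]
By \eqref{E:speed}, the arithmetic--geometric mean inequality and \eqref{E:cost},
\[
\int\big(\sd(x,z)+\sd(z,y)\big)\,d\lambda_n=\E\,\sd(\gamma_s,\gamma_{s'})\le\frac{\mathcal E_0}{2\eta}+\frac\eta2\,\E(s'-s)\le W(\alpha,\beta)+\frac\eta2 .
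\]
Keep $q$ fixed and let $n\to\infty$, so that $\eta\to0$. The densities $f_n$ are uniformly integrable for the finite, hence tight, measure $m|_Z$. Along a subsequence $f_n\to f$ weakly in $L^1(m|_Z)$ and $\lambda_n\to\lambda$ weakly. By convexity, $\int f\log^+f\,dm\le C_0$. The limit $\lambda$ is an intermediate plan with $z$-marginal $fm$, concentrated on $\{0<\sd(x,z)\le2D/q\}$. Since $q$ is arbitrary, Lemma \ref{L:evol} applies.
\end{proof}

\subsection{Example}\label{Ss:cube}

Let $X=\prod_{i\ge1}[0,2^{-i}]\subset\ell^2$, with the norm distance, and let $m$ be the product of the normalized Lebesgue measures. This compact space is the limit of its finite-dimensional sections, which are convex boxes. By stability \cite{Stu,LV} it satisfies $\CD(0,\infty)$.

By the law of large numbers there is a compact set $K$, with $m(K)>0$, on which
\[
\lim_{n\to\infty}\frac1n\sum_{i\le n}2^ix_i=\frac12 .
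\]
The points between $x\in K$ and $0$ are the points $tx$ with $0\le t\le1$. For them the limit is $t/2$, so they lie outside $K$ unless $t=1$. By Corollary \ref{C:no}, the Monge problem from $\mu=m|_K/m(K)$ to $(\mu+\delta_0)/2$ has no solution. This completes the proof of Theorem \ref{T:B}.

\section{An application}\label{S:app}

Let $(Y,\sd)$ be a geodesic space whose closed balls are compact, and let $X\subset Y$ be open or closed. Then $X$ is Polish, and
\[
\sd_X(x,y):=\inf\{\operatorname{length}(\gamma):\ \gamma\text{ is a curve in $X$ from $x$ to $y$}\}
\]
is a length distance with values in $[0,+\infty]$.

If the closed ball of $Y$ with centre $o$ and radius $2r$ lies in $X$, then so does every geodesic joining two points of the concentric closed ball $B$ of radius $r$. Hence $\sd_X=\sd$ on $B\times B$. Since $\sd_X\ge\sd$ everywhere, $B$ is a regular ball for both distances. For open $X$ this also shows that $\sd_X$ is continuous. For closed $X$ it is lower semicontinuous, by the Arzel\`a--Ascoli theorem and the lower semicontinuity of length.

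\begin{theorem}\label{T:obstacle}
A $\sigma$-finite Borel measure $m$ concentrated on $\inte X$ has the Monge property in $(X,\sd_X)$ if and only if it has it in $(Y,\sd)$.
\end{theorem}

\begin{proof}
Every point of $\inte X$ is the centre of a ball $B$ as above. If $(\alpha,\beta)$ is supported in $B$ and $\sigma\ll\alpha$, the three costs in \eqref{E:return} are the same for $\sd$ and for $\sd_X$. Suppose that $m$ has the Monge property for one of the two distances. By Theorem \ref{T:A}, all separated pairs supported in $B$ with $\alpha\ll m$ return for that distance, hence for the other. Proposition \ref{P:local} gives the claim.
\end{proof}

Together with Corollary \ref{C:mcp}, this proves the first part of Theorem \ref{T:C}. It also proves the same statement for obstacles in any $\MCP(\kappa,N)$ space with $N<\infty$.

\subsection{Example}

We construct a planar set in which the initial points of a family of geodesics have positive area. For disjoint segments in $\R^3$ this phenomenon goes back to Larman \cite{Lar}; see also \cite{AKP}.

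\begin{proposition}\label{P:example}
There are probability measures $\mu\ll\mathcal L^2$ and $\nu$ on $\R^2$ for which the Monge problem has no solution for either of the following costs:
\begin{enumerate}
\item $\sd_X$, for any norm, where $X$ is a suitable compact set that contains both supports, is the closure of its interior and has finite $\sd_X$-diameter;
\item the length distance $\sd_w$ defined by $\int w(\gamma)\|\dot\gamma\|_1$, for a suitable $w\in C^\infty(\R^2;[1,2])$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\it Step 1.} Fix $\ve_n\in(0,1/2)$ with $\sum_n\ve_n<+\infty$. The only square of generation $0$ is $[0,1]^2$. Given a square $Q$ of generation $n$, identify it with $[0,2]^2$ by a translation and a dilation, and write $\ve=\ve_n$. Its four \emph{children} are the squares $(i,j)+[\ve,1-\ve]^2$ with $i,j\in\{0,1\}$. Let $K$ be the set of points that belong to a square of every generation. It is compact and $\mathcal L^2(K)=\prod_n(1-2\ve_n)^2>0$.

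Let $e(Q)$ be the lower left corner of $Q$, let $o=e([0,1]^2)\notin K$, and let $G_Q$ be the interior of $Q$ minus its children. In the coordinates above, join $(0,0)$ by segments to $(\ve,\ve)$, $(1+\ve,\ve)$ and $(\ve,1+\ve)$. Join it also to $(1+\ve,1+\ve)$ by the broken line through $(1,\ve)$. These four arcs lead from $e(Q)$ to the corners $e(Q')$ of the children. They are nondecreasing in both coordinates, and apart from their endpoints they lie in $G_Q$.

Let $P_Q$ be the union of the closed discs with centre $p$ on these arcs and radius half the distance from $p$ to $\R^2\setminus G_Q$. It is compact, it is the closure of its interior, and it lies in $G_Q$ except for the five endpoints. Set
\[
X:=K\cup\bigcup_QP_Q .
\]
Since $P_Q\subset Q$ and the diameters of the squares tend to zero, $X$ is compact and is the closure of its interior. The boundaries of distinct squares are disjoint, and they meet neither $K$ nor any of the sets $G_Q$. Therefore
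\begin{equation}\label{E:cut}
X\cap\partial Q=\{e(Q)\}\qquad\text{for every square }Q.
\end{equation}
Following the arcs, we can join $e(Q)$ to any $x\in K\cap Q$ by a curve in $X$ that is nondecreasing in both coordinates. Its $\ell^1$-length is $\|x-e(Q)\|_1$. It follows that $\sd_X$ is continuous on $(K\cup\{o\})^2$. Every other point of $X$ is joined to one of the arcs by a segment, so $\sd_X$ is bounded.

Let $\mu$ be the normalized Lebesgue measure on $K$, and let $\nu=(\mu+\delta_o)/2$.

\step2 Let $x\ne z$ be points of $K$. Choose a square $Q$ that contains $z$ but not $x$; it does not contain $o$. By \eqref{E:cut}, every curve in $X$ from $z$ to $x$ or to $o$ passes through $e=e(Q)\ne z$. Hence
\[
\sd_X(x,z)+\sd_X(z,o)=\sd_X(x,e)+2\,\sd_X(e,z)+\sd_X(e,o)>\sd_X(x,o).
\]
Corollary \ref{C:no} proves the first point.

\step3 Choose $w\in C^\infty(\R^2;[1,2])$ with $\{w=1\}=X$. The distance $\sd_w$ is continuous and geodesic. For $x\in K$ the monotone curve of Step 1 shows that $\sd_w(x,o)=\|x\|_1$. Every curve from $x$ to $o$ has $\ell^1$-length at least $\|x\|_1$, so every $\sd_w$-geodesic from $x$ to $o$ stays in $X$.

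If some $z\in K\setminus\{x\}$ were between $x$ and $o$, one of these geodesics would pass through $z$. As in Step 2 it would then pass twice through $e$, which is impossible. Corollary \ref{C:no} proves the second point.
\end{proof}

\appendix
\section{Notation}

\begin{tabbing}
\hspace{3.4cm}\=\kill
$\sd$, $\sd_X$ \> the cost; the length distance induced on a subset $X$\\
$P_1$, $P_2$ \> coordinate projections\\
$\mu|_A$, $T_\sharp\mu$ \> restriction and push forward of a measure\\
$\Pi(\mu,\nu)$ \> transference plans from $\mu$ to $\nu$\\
$W$, $W_2^2$ \> minimal transport costs for $\sd$ and $\sd^2$\\
$H$ \> entropy relative to $m$\\
$A_{t,y}$, $A_y^{\delta,\ve}$ \> evolutions of the set $A$ towards the point $y$\\
$\mathcal L^d$ \> Lebesgue measure on $\R^d$
\end{tabbing}

\end{document}
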